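# Positivity of the Lefschetz form on Deligne–Lusztig varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Fix a power $q$ of a prime $p$ and an algebraic closure $k$ of $\mathbf F_q$. Let $G$ be an adjoint simple group over $k$ with an $\mathbf F_q$-structure, split or not, and Frobenius map $F$. Write $X$ for the variety of Borel subgroups, $W$ for the Weyl group, $l$ for its length function, and $O_w\subset X\times X$ for the $G$-orbit indexed by $w\in W$.

Call $w$ *smooth* if $\bar O_w$ is smooth. Simple reflections are smooth, and so is the longest element $w_I$ of a standard parabolic subgroup $W_I$. For a sequence $\mathbf w=(w_1,\dots,w_r)$ of smooth elements, put
$$Z_{\mathbf w}=\{(B_0,\dots,B_r)\in X^{r+1}\mid (B_{i-1},B_i)\in\bar O_{w_i}\},\qquad X_{\mathbf w}=\{(B_i)\in Z_{\mathbf w}\mid B_r=F(B_0)\}.$$
Then $X_{\mathbf w}$ is a smooth projective $G^F$-variety of dimension $d=\sum l(w_i)$. When the $w_i$ are simple reflections, these include the smooth compactifications of all the Deligne–Lusztig varieties $X_w$ of [DL].

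A *polarization* $\eta$ of $X_{\mathbf w}$ will mean the restriction of an ample class in $\operatorname{Pic}(X^{r+1})\otimes\mathbf Q$. For a prime $\ell\ne p$, let $A^i\subset H^{2i}(X_{\mathbf w},\mathbf Q_\ell(i))$ be the $\mathbf Q$-span of the classes of algebraic cycles.

**Theorem 0.2.** *Suppose that $p$ is good for $G$. Then Grothendieck's standard conjecture of Hodge type holds for every $X_{\mathbf w}$ and every polarization $\eta$. That is, for $2i\le d$, the map $\eta^{d-2i}:A^i\to A^{d-i}$ is bijective and*
$$(-1)^i\deg(\eta^{d-2i}x^2)>0\qquad\text{for all } 0\ne x\in A^i\text{ with }\eta^{d-2i+1}x=0.$$
*Moreover $A^i\otimes\mathbf Q_\ell=H^{2i}(X_{\mathbf w},\mathbf Q_\ell(i))$, so the inequality concerns the whole cohomology of even degree.*

**0.3.** In [L3, 1.3], Lusztig proves rationality of unipotent representations using the Lefschetz form on the $\ell$-adic cohomology of Deligne–Lusztig varieties. An $\ell$-adic form has no sign, so only its symmetry can be used there. Theorem 0.2 shows that on the primitive cohomology of $X_{\mathbf w}$ in even degree this form comes from a definite rational form. In particular, for even $d$, the intersection form on $A^{d/2}$ has signature $\sum_i(-1)^i\dim H^{2i}(X_{\mathbf w})$.

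The Hodge standard conjecture is open in characteristic $p$ in general. Among Deligne–Lusztig varieties, Ito [I] proved it for the compactified Coxeter variety of $GL_n$, and Harashita [H] for Hermitian hypersurfaces. The spanning of cohomology by cycles was proved for one orthogonal family by Li and Zhang [LZ]. Theorem 0.2 has no restriction on the type, on $q$, or on $\mathbf w$. It extends to partial flag manifolds (3.10).

The main part of the proof works in every characteristic and gives the following.

**Theorem 0.4.** *Let $p$ be arbitrary. There are signs $\epsilon_\rho$, indexed by the unipotent representations $\rho$ of $G^F$, with the following property. For all $\mathbf w$, $\eta$ and $2i\le d$, the hermitian form $(-1)^i\epsilon_\rho\deg(\eta^{d-2i}x\bar x)$ is positive definite on the $\rho$-isotypic primitive classes of codimension $i$, taken with complex coefficients modulo numerical equivalence. The sign $\epsilon_\rho$ depends only on the cuspidal support of $\rho$, and is $1$ on the principal series.*

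For bad $p$ we do not determine the signs of the cuspidal representations. We also do not treat ample classes other than those of 0.1, or the Suzuki and Ree groups.

**0.5.** In Sec. 1 we attach an invertible motive to each unipotent representation. In Sec. 2 we degenerate the graph of Frobenius by a one-parameter subgroup. The limit is described by a complex whose terms are those found in characteristic $0$; only its differential depends on $q$. A lemma of Deligne and Saito, which needs positivity of the terms only, then gives Theorem 0.4. In Sec. 3 we find the signs using Kawanaka's generalized Gelfand–Graev representations.

The degeneration is the geometric Jacquet functor of [ENV], and Lemma 2.2 is a motivic variant of a result of Chen and Yom Din [CY]. The use of the Deligne–Saito lemma for algebraic cycles in characteristic $p$ also appears in [I].

## 1. The motive of a unipotent representation

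**1.1.** In Sections 1 and 2, $p$ is arbitrary. We use Beilinson motives [CD] with complex coefficients. A bar denotes conjugation of the coefficients, and $\ell$-adic realization is taken through an isomorphism $\mathbf C\cong\bar{\mathbf Q}_\ell$. Put $\mathbf L=1(-1)[-2]$. We write $h_c(Y)$ for the motive of $Y$ with compact supports, and $h(Y)$ when $Y$ is smooth and projective.

Fix $F$-stable opposite Borel subgroups $B=TU$ and $B^-=TU^-$. We stratify $X\times X$ and $G$ by the orbits of $B\times B$ or of $B\times B^-$. A motive on a stratified variety is *Tate* if it lies in the thick subcategory generated by the Tate twists of the extensions by zero of $1$ from the strata. On $X\times X$ one may instead take as generators the twists of direct images of $1$ from products of Bott–Samelson varieties. On $G$ one may take the inverse images of the corresponding objects on the flag manifold [SW].

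The higher $K$-groups of $k$ are torsion. Hence a Tate motive over $k$ is a direct sum of objects $1(n)[m]$, and a Chow motive which is Tate is a direct sum of powers of $\mathbf L$.

**1.2.** Define
$$X\times X\xleftarrow{\ \alpha\ }G\times Z_{\mathbf w}\xrightarrow{\ \beta\ }G,\qquad \alpha(g,(B_i))=(B_0,g^{-1}B_r),$$
where $\beta$ is the projection. The map $\alpha$ is smooth and $\beta$ is projective. Put $\Theta=\beta_*\alpha^*$. Applied to a Bott–Samelson generator, $\Theta$ gives the direct image of $1$ from a variety of galleries joining $B$ to $gB$ or $gB^-$. So $\Theta$ preserves Tate motives.

Let $B$ act on $X\times X$ through the second factor, and on $G\times Z_{\mathbf w}$ and $G$ by $g\mapsto gb^{-1}$. Then $\alpha$ and $\beta$ are equivariant. Hence $\Theta$ commutes with the averaging functor $\operatorname{Av}(\mathcal A)=\operatorname{act}_!(1_U\boxtimes\mathcal A)$.

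Let $\Delta\subset X\times X$ be the diagonal and $\Delta_F=(F\times1)^{-1}\Delta$ the graph of $F$. Let $\operatorname{La}(h)=h^{-1}F(h)$ be the Lang map. The map $(x,h)\mapsto(\operatorname{La}(h),h^{-1}x)$ identifies $(X_{\mathbf w}\times G)/G^F$ with $\alpha^{-1}(\Delta_F)$; this also proves that $X_{\mathbf w}$ is smooth. Write
$$h(X_{\mathbf w})=\bigoplus_\rho\rho\otimes H_\rho(\mathbf w),$$
where $\rho$ runs over the irreducible representations of $G^F$. Then
$$\mathcal D:=\Theta(1_{\Delta_F})=\bigoplus_\rho\mathcal E_\rho\otimes H_\rho(\mathbf w),$$
where $\mathcal E_\rho$ is the Artin motive on $G$ defined by $\rho$ and the Lang covering.

On a product of two Schubert cells, $\operatorname{Av}(1_\Delta)$ is $0$ or a power of $\mathbf L$. Therefore
$$\operatorname{Av}\mathcal D=\Theta(F\times1)^*\operatorname{Av}(1_\Delta)\quad\text{is Tate.}\tag{a}$$

**Lemma 1.3.** *We have $H_\rho(\mathbf w)=0$ unless $\rho$ is unipotent. For unipotent $\rho$ there is an invertible Chow motive $M_\rho$ such that, for every $\mathbf w$,*
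$$H_\rho(\mathbf w)=\bigoplus_iM_\rho\otimes\mathbf L^i\otimes V^i_\rho(\mathbf w),$$
*where the $V^i_\rho(\mathbf w)$ are finite-dimensional vector spaces.*

The stalk of $\operatorname{Av}\mathcal E_\rho$ at a representative $\dot w$ of $w$ is $(\rho\otimes h_c(\operatorname{La}^{-1}(\dot wU)))^{G^F}$. Decompose it under the finite torus acting on $\operatorname{La}^{-1}(\dot wU)$. By [DL, 7.7], for some $w$ we obtain a summand $S$ of nonzero Euler characteristic. Then $1$ is a summand of $S\otimes S^\vee$.

Let $H$ be a finite direct sum of motives $H_\rho(\mathbf w)\otimes\mathbf L^a$, with $\mathbf w$ and $a$ varying. By 1.2(a), $S\otimes H$ is Tate. Hence so is $H\otimes H^\vee$, which is therefore a sum of powers of $\mathbf L$. If $\rho$ is not unipotent, $H$ has no cohomology, so $H=0$.

In general it follows that the trace form on $\operatorname{End}H$ is nondegenerate. So $\operatorname{End}H$ equals its quotient by numerical equivalence, which is semisimple [J]. Let $M$ be an indecomposable summand of $H$; then $\operatorname{End}M=\mathbf C$. A summand $\mathbf L^n$ of $M\otimes M^\vee$ gives a nonzero map $M\otimes\mathbf L^n\to M$. By semisimplicity this map is an isomorphism, so $n=0$, and such a summand occurs only once. Thus $M$ is invertible. If $M'$ is another indecomposable summand, $M'\otimes M^\vee$ is invertible and Tate, hence a power of $\mathbf L$. ∎

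**1.4.** Let $\mathcal H$ be the Hecke algebra of $W$ over $\mathbf C(v)$ with parameter $v^2$, and put $T_{\mathbf w}=\prod_i\sum_{y\le w_i}T_y$. By [L1, 3.8] and the decomposition theorem,
$$\sum_j(-v)^jH^j(X_{\mathbf w})=\sum_E\operatorname{tr}(T_{\mathbf w}F,\tilde E)\,R_{\tilde E}.\tag{a}$$
Here $E$ runs over the $F$-stable irreducible representations of $W$, with chosen extensions $\tilde E$, and $R_{\tilde E}$ is the almost character. For split $G$ we omit $F$ and the tilde.

**1.5.** The realization of $M_\rho$ is a line, lying in some degree $n_\rho$. Poincaré duality gives a perfect hermitian pairing $h(X_{\mathbf w})\otimes\overline{h(X_{\mathbf w})}\to\mathbf L^d$. Choose a positive invariant form on $\rho$ and a hermitian isomorphism $b_\rho:M_\rho\otimes\bar M_\rho\to\mathbf L^{n_\rho}$. The latter is unique up to a real scalar.

Then $V_\rho(\mathbf w)=\bigoplus_iV^i_\rho(\mathbf w)$ acquires a hermitian form pairing $V^i$ with $V^{e-i}$, where $e=d-n_\rho$. It also acquires an operator $\eta:V^i\to V^{i+1}$. We call such a space *polarized* if, for $2i\le e$, the map $\eta^{e-2i}:V^i\to V^{e-i}$ is bijective and $(-1)^i\langle x,\eta^{e-2i}x\rangle>0$ for all nonzero $x\in V^i$ killed by $\eta^{e-2i+1}$.

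**Theorem 1.6.** *One can choose $b_\rho$ so that $V_\rho(\mathbf w)$ is polarized for all $\mathbf w$ and all $\eta$.*

This will be proved in 2.8.

## 2. Degenerating the graph of Frobenius

**2.1.** Constructions which do not involve $F$ make sense over each of the bases $\mathbf Z$, $k$, $\mathbf C$. Fix a regular dominant cocharacter $\lambda$ of $T$. Let $Y$ be $X\times X$ or $G$, with the action of 1.2. Define $a:Y\times\mathbf G_m\to Y$ by $a(y,t)=\lambda(t)^{-1}y$. Let $j$ and $i$ be the inclusions of $Y\times\mathbf G_m$ and $Y\times0$ in $Y\times\mathbf A^1$. Put
$$J\mathcal A=i^*j_*(a^*\mathcal A\otimes\operatorname{Log}).$$
Here $\operatorname{Log}$ is the logarithm ind-motive on $\mathbf G_m$, so that $i^*j_*(-\otimes\operatorname{Log})$ is the unipotent nearby cycle functor [A, 3.6].

There is a monodromy operator $N:J\mathcal A\to J\mathcal A\otimes\mathbf L[2]$. Since $\operatorname{Log}$ is an algebra, a pairing $\mathcal A\otimes\bar{\mathcal A}\to\mathbf L^e$ induces one on $J\mathcal A$, for which $N$ is skew-adjoint. The functor $J$ commutes, compatibly with these structures, with smooth inverse images, proper direct images and inverse images by universal homeomorphisms. In particular it commutes with $\Theta$ and $(F\times1)^*$.

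Restriction to $t=0$ and to $t=1$ gives natural maps $J\mathcal A\leftarrow\operatorname{pr}_*(a^*\mathcal A\otimes\operatorname{Log})\to\mathcal A$. They are isomorphisms when $\mathcal A$ is equivariant for $\lambda$. Hence
$$J\mathcal A\cong\mathcal A\quad\text{naturally, for Tate }\mathcal A.\tag{a}$$

**Lemma 2.2.** *For any motive $\mathcal A$ on $X\times X$, the canonical map $\operatorname{Av}J\mathcal A\to J\operatorname{Av}\mathcal A$ is an isomorphism.*

Use coordinates $(y,u,y',t)$ on $X\times U\times X\times\mathbf A^1$, and let $\pi$ forget $u$. Over $t\neq0$, let $\mathcal K$ be the inverse image of $\mathcal A$ under the map to $(y,\lambda(t)^{-1}u^{-1}y')$. As $\operatorname{Log}$ is a colimit of iterated extensions of Tate twists of $1$, it suffices to show that the cone $\mathcal C$ of $\pi_!j_*\mathcal K\to j_*\pi_!\mathcal K$ vanishes. This cone is supported on $t=0$ and is $U$-equivariant in $y'$.

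Both $j_*\mathcal K$ and $j_*\pi_!\mathcal K$ are equivariant for the action
$$s(y,u,y',t)=(y,\lambda(s)u\lambda(s)^{-1},\lambda(s)y',st).$$
The fixed components are copies of $X$ indexed by $z\in W$. The attracting set of the component $z$ is $X\times U\times U\dot zB/B\times\mathbf A^1$; the factor $U$ is omitted after applying $\pi$. The repelling set lies in $t=0$.

Since $i^!j_*=0$, Braden's theorem (see [CHS] for motives) shows that both hyperbolic restrictions vanish. So the direct image with compact supports of $\mathcal C|_{X\times U\dot zB/B\times0}$ to $X$ is zero. As $\mathcal C$ is constant along the affine space $U\dot zB/B$, we get $\mathcal C=0$. ∎

**Lemma 2.3.** (a) *The motive $\Psi=J(1_\Delta)$ is Tate for the orbits of $B\times B^-$. Its formation commutes with base change from $\mathbf Z$ to $k$ and to $\mathbf C$.*

(b) *For unipotent $\rho$, the motive $J(\mathcal E_\rho\otimes M_\rho)$ on $G$ is Tate and nonzero.*

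The family $\{y'=\lambda(t)y\}$ is preserved by $(u,\lambda(t)u\lambda(t)^{-1})$ for $u\in U$, and by $(\lambda(t)^{-1}u\lambda(t),u)$ for $u\in U^-$. These actions extend to $t=0$, where they become the action of $U\times U^-$. So $\Psi$ is $U\times U^-$-equivariant.

Let $\mathcal A$ be any $U\times U^-$-equivariant motive, and let $\mathcal A_z$ be its restriction to $X\times\dot zB/B$. Stratify $U\dot zB/B$ by the $U^-$-orbits. The strata are open Richardson varieties, which have Tate motives, and the stratum indexed by $z$ is a point. Thus, up to twist, $(\operatorname{Av}\mathcal A)_z$ is an iterated extension of one copy of $\mathcal A_z$ and of twists and shifts of the $\mathcal A_{z'}$ with $z'<z$. By induction on $z$, if $\operatorname{Av}\mathcal A$ is Tate (resp. zero), then so is $\mathcal A$.

By 2.2 and 2.1(a), $\operatorname{Av}\Psi\cong\operatorname{Av}(1_\Delta)$, compatibly with base change. Applying the preceding remark to $\Psi$ and to the cone of the base change map proves (a).

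It follows that $J\mathcal D=\Theta(F\times1)^*\Psi$ is Tate. The motive $\mathcal A=\mathcal E_\rho\otimes M_\rho$ is a summand of a twist of some $\mathcal D$, so $J\mathcal A$ is Tate. Applying $\Theta$ to 2.2 and passing to this summand gives $\operatorname{Av}J\mathcal A\cong J\operatorname{Av}\mathcal A$. Now $\operatorname{Av}\mathcal A$ is Tate by 1.2(a), and nonzero by the proof of 1.3. Hence (b) follows from 2.1(a). ∎

**2.4.** On $X\times X$ or $G$, let $\mathcal P$ be the additive category of summands of finite sums of the Bott–Samelson generators tensored with powers of $\mathbf L$. Its morphism spaces are Chow groups of cellular varieties, or of torus torsors over them. So $\mathcal P$ is the same over $\mathbf Z$, $k$ and $\mathbf C$.

The category $\mathcal P$ is the heart of a bounded weight structure on Tate motives [SW, ES]. There is therefore a conservative weight complex functor from Tate motives to $K^b(\mathcal P)$. It commutes with base change, duality, $\Theta$ and $(F\times1)^*$; see [Bo, So].

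By the decomposition theorem over $\mathbf C$, the indecomposable objects of $\mathcal P$ are the $I_u\otimes\mathbf L^i$. Here $u$ is a stratum, of codimension $c(u)$ say, and $I_u$ is its intersection motive, normalized to be $1$ on $u$. The Gysin pairing on $u$ extends to a canonical pairing $I_u\otimes\bar I_u\to\mathbf L^{-c(u)}$. Let $m^i_u(P)$ be the multiplicity space of $I_u\otimes\mathbf L^i$ in $P$, that is, $\operatorname{Hom}(I_u\otimes\mathbf L^i,P)$ modulo the radical.

For a complex $K$ in $\mathcal P$, put $m(K)=\bigoplus m^i_u(K^j)$. For a Tate motive $\mathcal A$ with weight complex $K$, let $\mathbf m(\mathcal A)$ be the cohomology of $m(K)$. It is the multiplicity space of the minimal weight complex, so it is nonzero when $\mathcal A\ne0$.

**2.5.** Suppose that $K$ carries a hermitian pairing into $\mathbf L^e$ and two commuting chain maps: a skew-adjoint $N:K\to K\otimes\mathbf L[2]$ and a self-adjoint $\eta:K\to K\otimes\mathbf L^{-1}$. Give $m^i_u(K^j)$ the bidegree $(j,\kappa)$, where
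$$\kappa=2i+j-c(u)-e.$$
The pairing matches $(j,\kappa)$ with $(-j,-\kappa)$. The operators $N$, $\eta$ and the differential have bidegrees $(2,0)$, $(0,2)$ and $(1,1)$.

Such a bigraded space is *polarized* if two conditions hold for $j,\kappa\le0$. First, $N^{-j}$ and $\eta^{-\kappa}$ map the part of bidegree $(j,\kappa)$ isomorphically onto the parts of bidegrees $(-j,\kappa)$ and $(j,-\kappa)$. Second,
$$s_j(-1)^i\langle x,N^{-j}\eta^{-\kappa}x\rangle>0$$
for all nonzero $x$ of indices $(u,i,j)$ killed by $N^{1-j}$ and $\eta^{1-\kappa}$. The signs $s_j$, with $s_0=1$, are those prescribed by the conventions of Hodge theory. We need only that they depend on $j$ alone. **This definition does not involve the differential.**

We use two results of Hodge theory. The first is a statement about $\mathcal P$, so it may be checked over $\mathbf C$.

(a) For every stratum $u$ of $X\times X$, the space $m(\Theta I_u)$ is polarized, with $N=0$ and $\eta$ an ample class on $Z_{\mathbf w}$. This is the relative hard Lefschetz theorem together with the relative Hodge–Riemann relations for $\beta$ [Sa, 5.3.1], [CM].

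(b) If $m(K)$ is polarized, so is its cohomology. This is the Deligne–Saito lemma [Sa, 4.2.2], [GN, 4.5]. Its hypothesis on the differential is the adjointness which expresses that the pairing is a map of complexes.

**Lemma 2.6.** *Let $K$ be the minimal weight complex of $\Psi$. The monodromy of $\Psi$, and the pairing induced by the Gysin pairing on $1_\Delta$, are represented by unique chain maps. The space $m(K)$ lies in $\kappa=0$ and is polarized, with $\eta=0$.*

By 2.3(a) we may work over $\mathbf C$. The Hodge realization commutes with the six operations [Tu] and is fully faithful on $\mathcal P(X\times X)$. It takes $\Psi[\dim X]$ to the unipotent nearby cycles of the constant polarized Hodge module on $\{y'=\lambda(t)y\}$. This is a mixed Hodge module, so the terms of $K$ realize, up to shift, to its weight-graded pieces. This gives $\kappa=0$.

A homotopy between the chain maps in question would consist of morphisms of negative degree between perverse sheaves. So there are no nonzero homotopies. The chain maps are therefore unique, and they satisfy the symmetry and adjointness relations exactly.

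By [Sa, 5.1–5.2], the weight filtration is the monodromy filtration, and $\langle\,\cdot\,,N^{-j}\cdot\,\rangle$ polarizes its primitive parts. This is the last assertion. (The signs can be read off on a semistable model, whose weight complex consists of twists of the constant sheaves on the strata. After direct image they take the form $s_j(-1)^i$, independently of $u$.) ∎

**Proposition 2.7.** *The space $\mathbf m(J\mathcal D)$ is polarized, for $N$, $\eta$ and the pairing induced by Poincaré duality on $X_{\mathbf w}$.*

The weight complex of $J(1_{\Delta_F})$ is $K'=(F\times1)^*K$, with the induced monodromy and pairing. The map $F\times1$ is a universal homeomorphism permuting the strata. So $(F\times1)^*$ permutes the objects $I_u$ and preserves $c(u)$. It multiplies their canonical pairings by positive powers of $q$, as one sees from the Gysin class of each stratum.

Thus $m(K')$ is obtained from $m(K)$ by relabelling the $u$ and multiplying the form on each $m_u$ by a positive constant. Hence $m(K')$ is polarized. The differential of $K'$ differs from that of $K$, but this plays no role.

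The weight complex of $J\mathcal D$ is $\Theta K'$. Without its differential,
$$m(\Theta K')=\bigoplus_u m(\Theta I_u)\otimes m_u(K'),$$
with the product form. The operator $\eta$ acts on the first factor and $N$ on the second. By 2.5(a) this space is polarized, and by 2.5(b) so is its cohomology $\mathbf m(J\mathcal D)$.

Finally, the Gysin pairing on $1_\Delta$ pulls back to the one on $1_{\Delta_F}$. Under $\Theta$ the latter becomes Poincaré duality along the fibres of $\alpha^{-1}(\Delta_F)\to G$. Since $\eta$ is a $G$-equivariant class, its action on $\mathcal D$ is induced by its action on $h(X_{\mathbf w})$. ∎

**2.8.** We prove Theorem 1.6. Put $\mathbf m_\rho=\mathbf m(J(\mathcal E_\rho\otimes M_\rho))$. It is nonzero by 2.3(b), and carries $N$ and a pairing induced by $b_\rho$. None of this depends on $\mathbf w$ or $\eta$. By functoriality there is an orthogonal decomposition
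$$\mathbf m(J\mathcal D)=\bigoplus_\rho V_\rho(\mathbf w)\otimes\mathbf m_\rho.$$
The form is the product form, $\eta$ acts on the first factor, and $N$ on the second. By 2.7 each summand is polarized.

The space $V_\rho(\mathbf w)$ is symmetric about its middle degree, and nonzero for some $\mathbf w$. So hard Lefschetz for $\eta$ forces $\mathbf m_\rho$ to lie in $\kappa=0$, and it then holds on every $V_\rho(\mathbf w)$.

Fix a nonzero homogeneous $m\in\mathbf m_\rho$, of indices $(u,i_0,j)$ with $j$ minimal. It is killed by $N^{1-j}$. If $0\neq x\in V^i_\rho(\mathbf w)$ is primitive, 2.7 applied to $x\otimes m$ gives
$$(-1)^i\langle x,\eta^{d-n_\rho-2i}x\rangle\cdot s_j(-1)^{i_0}\langle m,N^{-j}m\rangle>0.$$
The second factor is a constant independent of $\mathbf w$, $\eta$, $i$ and $x$. Replacing $b_\rho$ by $-b_\rho$ if necessary, we obtain the theorem. ∎

## 3. The signs

**3.1.** Consider pairs $(M,b)$, with $M$ an invertible Chow motive and $b$ a perfect hermitian pairing into a power of $\mathbf L$. Their isomorphism classes form an abelian group under $\otimes$. Let $\Pi$ be its quotient by the subgroup generated by $(\mathbf L,-1)$. Theorem 1.6 gives a well-defined class $\mu_\rho=(M_\rho,b_\rho)\in\Pi$. It is $1$ exactly when we can take $M_\rho=1$ and $b_\rho=1$.

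Suppose that the entries of $\mathbf w$ lie in the Weyl group of an $F$-stable standard Levi subgroup. Then $X_{\mathbf w}$ is a disjoint union of copies of the corresponding variety for the Levi subgroup, and $h(X_{\mathbf w})$ is obtained by Harish-Chandra induction. So $\mu_\rho$ equals the class attached to the cuspidal support of $\rho$. In particular $\mu_\rho=1$ on the principal series.

Theorem 0.4 follows. Indeed, $\rho$ contributes no cycles modulo numerical equivalence unless $M_\rho$ is a power of $\mathbf L$. In that case take $M_\rho=1$ and $\epsilon_\rho=b_\rho$, normalized to be $\pm1$.

Let $H$ be a motive with a pairing and an operator $\eta$ which is an orthogonal sum of objects $(M,b)\otimes V$, with $V$ polarized. Put
$$[H]=\sum(M,b)\sum_i\dim V^i\,(-v)^{n+2i}\in\mathbf Z[\Pi][v^{\pm1}],$$
where $n$ is the degree of $M$. This is well defined by Sylvester's law, applied to the primitive parts of the spaces $\operatorname{Hom}(M\otimes\mathbf L^i,H)$. A tensor product of polarized spaces is polarized, so $[H\otimes H']=[H][H']$.

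If $\chi$ is a linear character of a subgroup of $G^F$, then 1.4(a) and 1.6 give, for the $\chi$-isotypic part,
$$[h(X_{\mathbf w})_\chi]=\sum_\rho\langle\rho,\operatorname{Ind}\chi\rangle\,\mu_\rho\sum_E\langle\rho,R_{\tilde E}\rangle\operatorname{tr}(T_{\mathbf w}F,\tilde E).\tag{a}$$

**Theorem 3.2.** *Let $p$ be good and let $\rho$ be cuspidal unipotent. If $G$ is not of type ${}^2A$ or $E_7$, then $\mu_\rho=1$. In those two types, either $\mu_\rho=1$ or $n_\rho$ is odd.*

The proof occupies 3.3–3.8. We use induction on the rank, treating the split form before the non-split forms. The Levi subgroup in a cuspidal support has simple or trivial adjoint group, so the induction hypothesis applies to it. In type $E_7$ the integer $n_\rho$ is odd; see the proof of [L3, 1.4].

**3.3.** We recall the facts needed about generalized Gelfand–Graev representations. In type $A$, replace $G$ by $GL_n$. Fix a nondegenerate invariant form on $\mathfrak g=\operatorname{Lie}G$ defined over $\mathbf F_q$, and a nontrivial character $\psi_0$ of $\mathbf F_p$. Let $\mathcal L$ be the corresponding Artin–Schreier motive on $\mathbf A^1$.

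Let $f\in\mathfrak g^F$ lie in the nilpotent class $C$. Choose a cocharacter $\gamma$ over $\mathbf F_q$ such that $-\gamma$ is associated to $f$. It gives a grading $\mathfrak g=\bigoplus\mathfrak g_i$ with $f\in\mathfrak g_{-2}$. Let $U_i$, for $i\geq1$, be the unipotent group with Lie algebra $\mathfrak g_{\ge i}$. Let $Q$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\le0}$.

Pairing with $f$ defines a homomorphism $\psi:U_2\to U_2/U_3=\mathfrak g_2\to\mathbf G_a$, and a character $\chi_f=\psi_0\circ\operatorname{Tr}\circ\,\psi$ of $U_2^F$. The induced representation $\operatorname{Ind}\chi_f$ is a multiple of Kawanaka's representation $\Gamma_f$. It equals $\Gamma_f$ when $C$ is even.

For $\rho$ in the family $\mathcal F$, let $C_\rho$ be the special class attached to $\mathcal F\otimes\operatorname{sgn}$. The following two statements are proved in [L2, §11] and [GM, 3.8], and hold for all good $p$ by [Ta].

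(a) The representation $\rho$ occurs in $\Gamma_f$ for some $f\in C_\rho^F$. If it occurs in $\Gamma_f$ with $f\in C$, then $\dim C\le\dim C_\rho$, with equality only if $C=C_\rho$.

(b) Suppose that $G$ is split and not of type $E_7$, and that $\mathcal F$ contains a cuspidal representation. Let $E_0$ be the special representation of $\mathcal F$. Then for $\rho\in\mathcal F$,
$$\sum_{f\in C_\rho^F/G^F}|A(f)^F|^{-1}\langle\rho,\Gamma_f\rangle=\langle\rho,R_{E_0}\rangle>0.$$
Here $A(f)$ is the component group of the centralizer. The weights $|A(f)^F|^{-1}$ add up to $1$.

We also need:

(c) If $\langle\rho,R_{\tilde E}\rangle\ne0$ and $E^{W_I}\ne0$, then $\dim C_\rho\le2(l(w_0)-l(w_I))$.

Indeed, $\dim C_\rho=2(l(w_0)-a(E\otimes\operatorname{sgn}))$, and $a(E\otimes\operatorname{sgn})\ge l(w_I)$ by [L1, 4.1].

Outside types ${}^2A$ and $E_7$, the class $C_\rho$ of a cuspidal $\rho$ is as follows [C, Ch. 13].

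| Type | $C_\rho$ |
|---|---|
| $B$ | $(2m+1,2m-1,2m-1,\dots,1,1)$ |
| $C$ | $(2m,2m,\dots,2,2)$ |
| $D$, ${}^2D$, ${}^3D_4$ | $(2m-1,2m-1,\dots,1,1)$ |
| $G_2$, $F_4$, $E_8$ | $G_2(a_1)$, $F_4(a_3)$, $E_8(a_7)$ |
| $E_6$, ${}^2E_6$ | $D_4(a_1)$ |

All these classes are even. In 3.4–3.7 we fix an even class $C$. Then $C$ is the Richardson class of $Q$, and the centralizer of $f$ lies in $Q$. Let $I$ be the type of $Q$, let $\pi:X\to G/Q$ be the projection, and let $y_0\in G/Q$ be the base point. The group $U_2$ acts simply transitively on the open cell $U_2y_0$.

**Lemma 3.4.** *The complement of $U_2y_0$ is a finite disjoint union of locally closed pieces, over each of which there is an algebraic family of homomorphisms $x_y:\mathbf G_a\to U_2\cap\operatorname{Stab}(y)$ with $\psi(x_y(t))=t$.*

Choose a maximal torus containing $\gamma$, and a Borel subgroup containing it and contained in the parabolic subgroup with Lie algebra $\mathfrak g_{\ge0}$. Parametrize each Schubert cell by $y=b\dot wy_0$, with $b$ in this Borel subgroup.

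If the root subgroup $x_\alpha$ lies in $U_2\cap\dot wQ\dot w^{-1}$, then $bx_\alpha(t)b^{-1}$ fixes $y$. Moreover
$$\psi(bx_\alpha(t)b^{-1})=(f',e_\alpha)\,t,$$
where $f'\in\mathfrak g_{-2}$ is the conjugate of $f$ by the inverse of the Levi component of $b$. So it suffices to show that, outside the open cell, one of these coefficients is nonzero.

If they all vanish, $f'$ lies in the nilradical of $\operatorname{Ad}(\dot w)\operatorname{Lie}Q$. The conjugates of $Q$ with this property form a single orbit under the centralizer of the Richardson element $f'$. This centralizer lies in $Q$. Hence $\dot wy_0=y_0$, and $y\in U_2y_0$. ∎

Call $\mathbf w$ *bordered* if $r\ge2$ and $w_1=w_r=w_I$.

**Lemma 3.5.** *For bordered $\mathbf w$, the element $\phi(\mathbf w)=[h(X_{\mathbf w})_{\chi_f}]$ depends only on $\mathbf w$ and on the class $C$ over $k$. It does not depend on $f$ or on the rational structure of $G$. Moreover $\phi(\mathbf w\mathbf w')=\phi(\mathbf w)\phi(\mathbf w')$.*

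We use the following observation. If $\mathbf G_a$ acts on a variety $Y$, and a function $\varphi$ satisfies $\varphi(t\cdot y)=\varphi(y)+t$, then $h_c(Y,\varphi^*\mathcal L)=0$. Indeed $Y=\varphi^{-1}(0)\times\mathbf A^1$.

The variety $X_{\mathbf w}$ consists of the galleries $(B_0,\dots,B_{r-1})$ of type $(w_1,\dots,w_{r-1})$ with $\pi(B_{r-1})=F\pi(B_0)$. The polarizations are the sums of ample classes pulled back from $B_0,\dots,B_{r-1}$. Let $X^\circ$ be the open subset where $\pi(B_0)\in U_2y_0$, and let $X'$ be its complement.

The motive $h_c(X')_{\chi_f}\otimes\mathbf L^{\dim U_2}$ is that of $(X'\times U_2)/U_2^F$ with coefficients in the Artin–Schreier motive of $\psi\circ\operatorname{La}$. (We may replace $f$ by $-f$ to fix conventions.) This quotient is the variety of pairs consisting of $u\in U_2$ and a gallery, such that
$$y=\pi(B_0)\notin U_2y_0,\qquad\pi(B_{r-1})=uF(y).$$
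The function is $\psi(u)$. Let $t\in\mathbf G_a$ act by applying $x_y(t)$ to the gallery and multiplying $u$ by it on the left. By 3.4 and the observation, $h_c(X')_{\chi_f}=0$.

Next let $Y_{\mathbf w}$ be the smooth variety of pairs consisting of $u\in U_2$ and a gallery, such that $\pi(B_0)=y_0$ and $\pi(B_{r-1})=uy_0$. Then $X^\circ$ is the pullback to $Y_{\mathbf w}$ of the Lang covering of $U_2$. Therefore
$$h(X_{\mathbf w})_{\chi_f}\cong h_c(Y_{\mathbf w},\psi(u)^*\mathcal L).$$
This isomorphism respects $\eta$. It respects the pairings given by cup product and trace, up to a positive factor. The right side does not involve $F$, and the pairs $(\gamma,f)$ are all conjugate over $k$. This proves the first assertion.

In $Y_{\mathbf w\mathbf w'}$, consider the junction point $y=\pi(B_{r-1})=\pi(B_r)$. The open subset where $y\in U_2y_0$ is $Y_{\mathbf w}\times Y_{\mathbf w'}$. On it, both $\psi$ and the polarization are the sums of those of the two factors. On the complement, let $x_y(t)$ act on $u$ and on the second half of the gallery. The observation shows that the complement contributes $0$. The Künneth isomorphism now gives the second assertion. ∎

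**3.6.** Let $G$ be split and not of type $E_7$. Let $\mathcal F$ be the family of its cuspidal unipotent representations, and $C$ the corresponding class. Put $1_I=\sum_{w\in W_I}T_w$. The elements $T_{\mathbf w}$ with $\mathbf w$ bordered span the split semisimple algebra $1_I\mathcal H1_I$. Its simple modules correspond to the $E$ with $E^{W_I}\ne0$.

Let $\xi$ be a unitary character of $\Pi$. Average 3.1(a) over $f$ with the weights of 3.3(b). By 3.3(a) and (c), only $\rho\in\mathcal F$ contributes. We obtain
$$\xi(\phi(\mathbf w))=\sum_{E:\,E^{W_I}\ne0}c_E\operatorname{tr}(T_{\mathbf w},E),\qquad c_E=\sum_{\rho\in\mathcal F}\langle\rho,R_{E_0}\rangle\langle\rho,R_E\rangle\,\xi(\mu_\rho).$$

By 3.5, the linear form $\sum c_E\operatorname{tr}(\cdot,E)$ on $1_I\mathcal H1_I$ is multiplicative. It is nonzero because $Y_{(w_I,w_I)}$ is a product of two flag manifolds on which $u=1$. So it is the character of a one-dimensional module, and $c_E=1$ for some $E$.

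The vectors $R_E$ and $R_{E_0}$ have norm $1$. Equality in the Cauchy–Schwarz inequality gives
$$\xi(\mu_\rho)\langle\rho,R_E\rangle=\langle\rho,R_{E_0}\rangle\qquad\text{for all }\rho\in\mathcal F.\tag{a}$$
We show that $E=E_0$, using the multiplicities given in [L1, 4.23].

In the classical types, the numbers $\langle\rho,R_{E_0}\rangle$ are all equal and $|\mathcal F|\ge4$. If $E\ne E_0$, the orthogonality of $R_E$ and $R_{E_0}$, together with (a), gives $\sum_{\rho\in\mathcal F}\xi(\mu_\rho)^{-1}=0$. This is impossible: only one $\rho\in\mathcal F$ is cuspidal, and $\mu_\rho=1$ for the others by induction.

In types $G_2,F_4,E_6,E_8$, the group attached to $\mathcal F$ is $S_n$ with $n=3,4,3,5$ respectively. Let $E$ have label $(x,\sigma)$. Taking $\rho$ with label $(1,1)$ in (a) gives $\sigma(1)/|Z_{S_n}(x)|=1/n!$. So $x=1$, and $\sigma$ is trivial or the sign character. In the second case, take $\rho$ with label $(g_2,1)$, where $g_2$ is a transposition. Then (a) gives $\xi(\mu_\rho)=-1$. But this $\rho$ is in the principal series in each of the four types, a contradiction.

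Thus $E=E_0$, and (a) gives $\xi(\mu_\rho)=1$. Unitary characters separate the elements of $\Pi$, so $\mu_\rho=1$ for all $\rho\in\mathcal F$.

**3.7.** Let $G$ be of type ${}^2D_n$, ${}^3D_4$ or ${}^2E_6$, let $\rho$ be cuspidal, and put $C=C_\rho$. For the split form of $G$, all unipotent representations have $\mu=1$, by 3.6 and induction. By 3.5, $\phi(\mathbf w)$ therefore involves only the element $1\in\Pi$, also for the non-split form. There is no cancellation in the definition of $[H]$. So it suffices to find $f$ and a bordered $\mathbf w$ such that $\rho$ occurs in both $\Gamma_f$ and $H^*(X_{\mathbf w})$.

The element $f$ exists by 3.3(a). Since $C$ is the Richardson class of $Q$, its Springer representation is $j_{W_I}^W(\operatorname{sgn})$ [LS]. Hence the special representation $E_0$ of the family of $\rho$ satisfies $E_0^{W_I}\ne0$. Also $\langle\rho,R_{\tilde E_0}\rangle\ne0$. The linear forms $h\mapsto\operatorname{tr}(hF,\tilde E)$ with $E^{W_I}\ne0$ are linearly independent on $1_I\mathcal H1_I$. So 1.4(a) provides $\mathbf w$.

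**3.8.** It remains to treat the unitary group of degree $m(m+1)/2$ and its cuspidal unipotent representation $\rho$. Here $f$ has Jordan blocks of sizes $m,m-1,\dots,1$, which we take to be mutually orthogonal.

Let $\tau$ be the cocharacter of weight $1$ on the blocks of even size and $0$ on the others. It splits $\mathfrak g_1$ as $\mathfrak g_1^+\oplus\mathfrak g_1^-$, according to the $\tau$-weights $\pm1$. The two summands have the same dimension $s$. They are exchanged by $F$ and are in duality under $b(x,y)=(f,[x,y])$.

Let $Q_+\supset Q$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\le0}\oplus\mathfrak g_1^+$, and let $I'$ be its type. Then $2\dim G/Q_+=\dim C$. Take $\mathbf w=(w_{I'})$. By 1.4(a) and 3.3(a),(c), the only representation which occurs in both $H^*(X_{\mathbf w})$ and $\Gamma_f$ is $\rho$.

The part of $X_{\mathbf w}$ over the open cell of $G/Q$ is $X_0\times Y$. Here $X_0$ is the variety of Borel subgroups of $Q$, and
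$$Y=\{u\in U_1\mid\operatorname{La}(u)\in U_1\cap Q_+\}.$$
On this open subset, $\eta$ is pulled back from an ample class on $X_0$.

We compute in the Heisenberg group $U_1/\ker\psi$. Write its elements as $a_+(x)a_-(y)z$, with $x\in\mathfrak g_1^+$, $y\in\mathfrak g_1^-$ and $z\in\mathbf G_a$ central. The condition defining $Y$ becomes
$$y=F(x),\qquad z^q-z=\pm b(x,F(x)).$$
In suitable coordinates over $k$, the right side is $\sum_{i=1}^sx_i^{q+1}$. Hence $h_c(Y)_{\chi_f}=S^{\otimes s}$, where $S$ is the $\psi_0$-part of $h^1$ of the smooth projective curve $D:t^p-t=x^{q+1}$.

The pairing on $S$ is perfect. So $h(X_0)\otimes S^{\otimes s}$ is an $\eta$-stable orthogonal summand of $h(X_{\mathbf w})_{\chi_f}$. If $s$ is odd, it follows that $n_\rho$ is odd.

Suppose that $s$ is even. The curve $D$ is a quotient of the Hermitian curve, so it is supersingular and $S\otimes S$ is a sum of copies of $\mathbf L$. By the Hodge index theorem for the surface $D\times D$, the form on $S\otimes S$ is negative definite. So $S^{\otimes s}$ is a sum of copies of $(\mathbf L,-1)^{\otimes s/2}$. As $h(X_0)$ is polarized, by Hodge theory in characteristic $0$, we get $\mu_\rho=1$. This completes the proof of Theorem 3.2. ∎

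**3.9.** We prove Theorem 0.2. By 3.1 and 3.2, every unipotent $\rho$ has $\mu_\rho=1$ or $n_\rho$ odd. The summands of $h(X_{\mathbf w})$ of the second kind have no cohomology in even degree, so their cycles are homologically trivial. For those of the first kind, take $M_\rho=1$ and $b_\rho=1$.

The summands of the first kind contribute $\bigoplus\rho\otimes V^i_\rho(\mathbf w)$ to the Chow group of codimension $i$ with complex coefficients. This space maps isomorphically onto $H^{2i}(X_{\mathbf w},\bar{\mathbf Q}_\ell(i))$, and the intersection pairing is perfect on it. Hence homological and numerical equivalence agree, and
$$A^i\otimes\mathbf C=\bigoplus_{\mu_\rho=1}\rho\otimes V^i_\rho(\mathbf w),$$
compatibly with $\eta$ and the hermitian forms. Theorem 1.6 now gives the result. ∎

**Corollary 3.10.** *Let $p$ be good and let $P$ be a parabolic subgroup of $G$. Let $O$ be a $G$-orbit in $G/P\times G/F(P)$ with smooth closure, and put $Y=\{y\in G/P\mid(y,F(y))\in\bar O\}$. The conclusions of Theorem 0.2 hold for $Y$ and any ample class $\eta'$ of $G/P$.*

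The inverse image of $Y$ in $X$ is $X_{(w)}$ for a smooth $w$. It is a bundle over $Y$ whose fibre is a flag manifold $X_0$. By the Leray–Hirsch theorem, $A^*(X_{(w)})$ is free over $A^*(Y)$, on homogeneous elements $e_a$ lifting a basis of $A^*(X_0)$. In particular $A^*(Y)\otimes\mathbf Q_\ell$ is the even cohomology of $Y$, and hard Lefschetz holds on $A^*(Y)$ by Deligne's theorem.

Let $\eta$ be ample on $X$. For rational $\varepsilon>0$, apply Theorem 0.2 to $\eta'+\varepsilon\eta$. Use the basis $\varepsilon^{\deg e_a}e_a$, and divide the pairing by $\varepsilon^{\dim X_0}$. As $\varepsilon\to0$, the operator and the pairing tend to those of the tensor product $A^*(Y)\otimes A^*(X_0)$. Hard Lefschetz holds in the limit, so the Hodge–Riemann inequalities hold there too. Apply them to $x\otimes1$, with $x\in A^*(Y)$ primitive. ∎

## References

[A] J. Ayoub, *Les six opérations de Grothendieck et le formalisme des cycles évanescents dans le monde motivique II*, Astérisque 315 (2007).

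[Bo] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes*, J. K-Theory 6 (2010).

[C] R. Carter, *Finite groups of Lie type*, Wiley, 1985.

[CHS] R. Cass, T. van den Hove and J. Scholbach, *The geometric Satake equivalence for integral motives*, arXiv:2211.04832.

[CM] M. de Cataldo and L. Migliorini, *The Hodge theory of algebraic maps*, Ann. Sci. ENS 38 (2005).

[CY] T.-H. Chen and A. Yom Din, *A formula for the geometric Jacquet functor and its character sheaf analogue*, Geom. Funct. Anal. 27 (2017).

[CD] D.-C. Cisinski and F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.

[DL] P. Deligne and G. Lusztig, *Representations of reductive groups over finite fields*, Ann. Math. 103 (1976).

[ES] J. Eberhardt and J. Scholbach, *Integral motivic sheaves and geometric representation theory*, Adv. Math. 412 (2023).

[ENV] M. Emerton, D. Nadler and K. Vilonen, *A geometric Jacquet functor*, Duke Math. J. 125 (2004).

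[GM] M. Geck and G. Malle, *On the existence of a unipotent support for the irreducible characters of a finite group of Lie type*, Trans. AMS 352 (2000).

[GN] F. Guillén and V. Navarro Aznar, *Sur le théorème local des cycles invariants*, Duke Math. J. 61 (1990).

[H] S. Harashita, *An explicit form of the standard conjecture of Hodge type for Hermitian varieties, with p-adic applications*, arXiv:2610.01731.

[I] T. Ito, *Weight-monodromy conjecture for p-adically uniformized varieties*, Invent. Math. 159 (2005).

[J] U. Jannsen, *Motives, numerical equivalence, and semi-simplicity*, Invent. Math. 107 (1992).

[LZ] C. Li and W. Zhang, *On the arithmetic Siegel–Weil formula for GSpin Shimura varieties*, arXiv:2106.15038.

[L1] G. Lusztig, *Characters of reductive groups over a finite field*, Ann. Math. Studies 107, 1984.

[L2] G. Lusztig, *A unipotent support for irreducible representations*, Adv. Math. 94 (1992).

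[L3] G. Lusztig, *Rationality properties of unipotent representations*, arXiv preprint, March 2001 (whose numbering is used here); J. Algebra 258 (2002).

[LS] G. Lusztig and N. Spaltenstein, *Induced unipotent classes*, J. London Math. Soc. 19 (1979).

[Sa] M. Saito, *Modules de Hodge polarisables*, Publ. RIMS 24 (1988).

[SW] W. Soergel and M. Wendt, *Perverse motives and graded derived category O*, J. Inst. Math. Jussieu 17 (2018).

[So] V. Sosnilo, *Theorem of the heart in negative K-theory for weight structures*, Doc. Math. 24 (2019).

[Ta] J. Taylor, *Generalized Gelfand–Graev representations in small characteristics*, Nagoya Math. J. 224 (2016).

[Tu] S. Tubach, *On the Nori and Hodge realisations of Voevodsky motives*, arXiv:2309.11999.
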